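\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vbar}{\overline{V}}
\newcommand{\phihat}{\widehat{\phi}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\sgn}{\operatorname{sgn}}

\newenvironment{Proof}{\par\noindent{\sc Proof:}}%
  {\hspace*{\fill}\nobreak$\Box$\par\medskip}
\newenvironment{ProofOf}[1]{\par\noindent{\sc Proof of #1:}}%
  {\hspace*{\fill}\nobreak$\Box$\par\medskip}

\newtheorem{Proposition}{Proposition}[section]
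\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[Sums of a square and a fourth power]%
{Higher descents and sums of \\ a square and a fourth power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a square-free sum of two squares. Whether $D$ is the sum of
a rational square and a rational fourth power can be tested by repeated
descent by $2$-isogeny on the elliptic curve $y^2 = x^3 - Dx$. We show
that, as $D$ varies, the pairings controlling these descents are
uniformly distributed at every level. It follows that the curve
$x^4+y^2=D$ survives every descent for a proportion $0.3281\ldots$ of
these $D$. By a recently announced $2$-converse theorem, this is also
the proportion with a rational point. The result is an analogue in
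genus one of Stevenhagen's conjecture on the negative Pell equation.
\end{abstract}

\maketitle

\section{Introduction}

Let $D>1$ be a square-free integer, and let $C_D$ be the smooth curve
of genus one with affine equation
\[ x^4 + y^2 = D. \]
Its points at infinity are not rational. So $C_D(\Q)$ is non-empty
precisely when $D$ is the sum of a rational square and a rational
fourth power. In that case $D$ belongs to the set $\DD$ of square-free
integers $D>1$ with no prime factor $p \equiv 3 \pmod 4$. The number of
elements of $\DD$ up to $N$ is asymptotic to a constant times
$N/\sqrt{\log N}$. Only $O(N^{3/4})$ of them come from integer points,
but others, such as
\[ 53 = (1/5)^4 + (182/25)^2, \]
come from rational points. Our aim is to count these.

For $D \in \DD$ the curve $C_D$ is everywhere locally soluble unless
$D \equiv 13 \pmod{16}$. When locally soluble it defines a class in
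$\Sha(E/\Q)[2]$, where $E$ is its Jacobian. Higher descents test
whether this class is divisible by $2$, by $4$, and so on. We say that
$C_D$ {\em survives every descent} if it is everywhere locally soluble
and its class is divisible in $\Sha(E/\Q)$ by every power of $2$. This
is necessary for $C_D$ to have a rational point, and sufficient if
$\Sha(E/\Q)$ is finite.

Let $A(k,b)$ be the probability that a random $k \times k$ alternating
matrix over $\F_2$ has kernel of dimension $b$. We put
$\alpha = \prod_{j \text{ odd}} (1-2^{-j})$ and
\[ \gamma = \sum_{k \ge 0} \frac{\alpha}{\prod_{j=1}^k (2^j-1)}
   \sum_{b=0}^k \frac{A(k,b)}{2^{k+b+1}-1} = 0.492189\ldots \]
All proportions are natural densities, with $\DD$ ordered by size.

\begin{Theorem}
\label{thm:main}
Among the $D \in \DD$ in a given class mod $16$, the proportion for
which $C_D$ survives every descent is
\[ \left\{ \begin{array}{ll}
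 \gamma & \text{ if } D \equiv 2,5,9,10 \pmod{16}, \\
 0 & \text{ if } D \equiv 1,13 \pmod{16}. \end{array} \right. \]
Moreover the $2^\infty$-Selmer group of $y^2 = x^3 - Dx$ has corank at
most $1$ for $100\%$ of $D \in \DD$.
\end{Theorem}

Theorem~\ref{thm:main} is unconditional. To obtain rational points we
need the $2$-converse theorem in the preprint \cite{OAI}: if an
elliptic curve over $\Q$ has a rational point of order $2$, and
$2^\infty$-Selmer corank at most $1$, then its Tate-Shafarevich group
is finite.

\begin{Corollary}
\label{cor:main}
The set of $D \in \DD$ that are the sum of a rational square and a
rational fourth power has upper density at most
$2\gamma/3 = 0.3281\ldots$ in $\DD$. Granting the $2$-converse theorem,
it has density exactly $2\gamma/3$, and a proportion
$4\gamma/5 = 0.3937\ldots$ of the everywhere locally soluble curves
$C_D$ have a rational point.
\end{Corollary}

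The model for this result is Stevenhagen's conjecture \cite{Ste} that
$x^2 - Dy^2 = -1$ is soluble in integers for a proportion $1-\alpha$ of
$D \in \DD$. Fouvry and Kl\"uners \cite{FK} gave upper and lower
bounds, and Koymans and Pagano \cite{KP} proved the conjecture by
extending the method of Smith \cite{Sm1}. For the related problem of
sums of two rational cubes, bounds are given in \cite{ABS} and
\cite{KS}. The Hasse principle for quadratic twists of a genus one
curve is studied in \cite{BM}. For the curves $y^2 = x^3 - Dx$, with
$D$ not restricted to $\DD$, the distribution of the first descent was
found by Kane and Thorne \cite{KT}. Higher descents on curves of this
shape go back to Bremner and Cassels \cite{BC}. We use them in the form
given by Fisher \cite{F}, where each descent is controlled by a pairing
$\Theta_m$.

We owe to Smith the basic strategy. One varies several prime factors of
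$D$, and relates the resulting sum of Cassels-Tate pairings to a
Frobenius element. His theorems \cite{Sm1}, \cite{Sm2} do not cover our
family, and there are three points to address.
\begin{itemize}
\item Our curves are quartic twists, by automorphisms not defined over
$\Q$. We write $\Theta_m$ in terms of the Magnus expansions of
Frobenius elements, that is, the Milnor invariants of primes \cite{Mo}.
The combinatorial part of Smith's method can then be replaced by the
Cauchy-Schwarz inequality.
\item The Selmer class of $C_D$ is the fixed class $-1$, and so does
not vary with the prime factors of $D$.
\item For $D \in \DD$ the Selmer groups of the $2$-isogeny and its dual
almost coincide. The leading terms of some combinations of pairings,
for example $\Theta_m(\xi,\xi)$ with $m$ even, then cancel. The same
difficulty arises in \cite{KP}, and we follow Koymans and Pagano in
meeting it by a reciprocity law in a multiquadratic field. The law we
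use is related to the spin of an involution in \cite{FIMR}.
\end{itemize}

In Section~\ref{sec:pair} we recall the pairings, and state our
equidistribution theorem. Section~\ref{sec:first} treats the first
descent. We give our formula for the pairings in Section~\ref{sec:ctp},
the reciprocity law in Section~\ref{sec:rec}, and the analytic estimate
in Section~\ref{sec:cheb}. These are combined in
Section~\ref{sec:equi}, and the constant $\gamma$ is computed in
Section~\ref{sec:density}.

\section{Higher descent pairings}
\label{sec:pair}

Let $D \in \DD$, and let $\phi : E \to E'$ be the usual $2$-isogeny
between
\[ E : y^2 = x^3 + 4Dx \qquad \text{ and } \qquad E' : y^2 = x^3 - Dx. \]
The Selmer groups $S_1 = S^{(\phi)}(E/\Q)$ and
$S'_1 = S^{(\phihat)}(E'/\Q)$ are subgroups of
$\Q^\times/(\Q^\times)^2$. They are cut out by the images $\LL_v$ of
$E'(\Q_v)$ and $\LL'_v$ of $E(\Q_v)$ in $\Q_v^\times/(\Q_v^\times)^2$,
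under the maps $(x,y) \mapsto x$. The points $(0,0)$ give $-D \in S_1$
and $D \in S'_1$. The groups $\LL_v$ and $\LL'_v$ are exact
annihilators for the Hilbert symbol $(~,~)_v$, which we take to have
values in $\F_2$. The map $(x,y) \mapsto (-x^2,xy)$ makes $C_D$ the
$\phi$-covering of $E'$ corresponding to $-1$.

Let $\Sel(m)$ be the Selmer group of the composite
$\cdots \to E \to E' \to E \to E'$ of $m$ isogenies, alternately $\phi$
and $\phihat$. Let $S_m$ be its image in $S_1$. Exchanging $E$ and $E'$
defines $S'_m \subset S'_1$. We put
\[ W_m = S_m/\langle -D \rangle \qquad \text{ and } \qquad
   W'_m = S'_m/\langle D \rangle. \]
By \cite[Theorem 2.1]{F} there are the following pairings with values
in $\F_2$. For $m$ odd, there are alternating pairings $\Theta_m$ on
$W_m$ and $\Theta'_m$ on $W'_m$, with kernels $W_{m+1}$ and $W'_{m+1}$.
For $m$ even, there is a pairing $\Theta_m$ on $W_m \times W'_m$, with
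left and right kernels $W_{m+1}$ and $W'_{m+1}$. In each case
$\Theta_m(\xi,\eta)$ is the Cassels-Tate pairing of $\eta$ with any
lift of $\xi$ to $\Sel(m)$.

For $m$ large, $S_m$ consists of the classes whose image in
$\Sha(E/\Q)$ is divisible by every power of $2$, and likewise for
$S'_m$. Therefore $\dim W_m + \dim W'_m$ decreases, in even steps, to
the $2^\infty$-Selmer corank. Moreover $C_D$ survives every descent if
and only if $-1 \in S_m$ for all $m$.

If $p \mid D$ is odd then $\LL_p = \LL'_p = \langle D \rangle$. Let $V$
be the group of classes, supported on $-1$, $2$ and the primes dividing
$D$, that satisfy these conditions at all odd $p \mid D$. It contains
$-1$, $S_1$ and $S'_1$. We put $\Vbar = V/\langle -1,D \rangle$.

The {\em R\'edei matrix} of $D$ is indexed by the primes dividing $D$.
Its off-diagonal entries are the Kronecker symbols, written in $\F_2$,
and its rows sum to zero. It is symmetric. Its kernel $\NN$ is the
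group of positive divisors of $D$ that lie in
$\langle D \rangle \subset \Q_p^\times/(\Q_p^\times)^2$ for all
$p \mid D$. This has index at most $4$ in $V$. We put
$k(D) = \dim \NN - 1$.

\begin{Lemma}
\label{lem:local}
The elements of $S'_1$ are positive. Moreover
\begin{enumerate}
\item if $D \equiv 2,5,9,10 \pmod{16}$ then $S_1 = \pm \NN$ and
$S'_1 = \NN$;
\item if $D \equiv 1 \pmod{16}$ then $-1 \in S_1$ and
$\dim S_1 = \dim S'_1$;
\item if $D \equiv 13 \pmod{16}$ then $-1 \notin S_1$.
\end{enumerate}
\end{Lemma}
\begin{Proof}
We have $\LL_\infty = \langle -1 \rangle$ and $\LL'_\infty = 1$. A
$2$-adic point on $C_D$ must be integral, so (iii) follows by reducing
mod $16$. In the other cases $D$ or $D-1$ is a square in $\Q_2$, or
$D-4$ is a fourth power. So $-1 \in \LL_2$, and $-1 \in S_1$.

We now use that $\dim \LL_2 + \dim \LL'_2 = 3$. If $D$ is even this
gives $\LL_2 = \langle -1,D \rangle$ and $\LL'_2 = \langle D \rangle$.
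If $D$ is odd then $E(\Q_2)$ has a point with $x=5$. If
$D \equiv 9 \pmod{16}$ then $E'(\Q_2)$ has a point with $x = 5s^2$,
where $25 s^4 = D+80$. So for $D \equiv 5,9 \pmod{16}$ we have
$\LL_2 = \langle -1,5 \rangle$ and $\LL'_2 = \langle 5 \rangle$. This
proves (i). If $D \equiv 1 \pmod{16}$ then $D$ is a fourth power in
$\Q_2$, and the point $(2,4)$ on $y^2=x^3+4x$ shows that
$\LL'_2 = \langle 2,5 \rangle$. Then (ii) follows from Cassels' formula
\cite{Ca}, which reads
$\dim S_1 - \dim S'_1 = \sum_v (\dim \LL_v - 1)$.
\end{Proof}

To compare different $D$ we list their prime factors in increasing
order, and identify elements of $V$ with their vectors of exponents.
The {\em $m$th history} of $D$ consists of $D$ mod $16$, the Kronecker
symbols between the primes dividing $2D$, and the spaces $S_l$ and
$S'_l$ for $l \le m$. Given an $m$th history $h$, let ${\mathcal B}_h$
be the space of pairs of alternating forms on $W_m$ and $W'_m$ if $m$
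is odd, and the space of bilinear forms on $W_m \times W'_m$ if $m$ is
even. Each $D$ with history $h$ gives an element
$\Theta(D) \in {\mathcal B}_h$, namely $(\Theta_m,\Theta'_m)$ or
$\Theta_m$.

\begin{Theorem}
\label{thm:equi}
Fix $m \ge 1$, and choose $D \in \DD \cap [1,N]$ uniformly at random.
Write $\Pr(h)$ for the probability that its $m$th history is $h$. Then
as $N \to \infty$,
\[ \sum_h \sum_{\theta \in {\mathcal B}_h} \left|
 \Pr(h \text{ and } \Theta(D) = \theta)
 - \frac{\Pr(h)}{|{\mathcal B}_h|} \right| \to 0. \]
\end{Theorem}

\section{The first descent}
\label{sec:first}

From now on $m$ is fixed and $N$ is large. Let $\lambda = \log\log N$
and $N_0 = \exp(e^{\sqrt{\lambda}})$. We call a quantity {\em
negligible} if it is $O(N_0^{-c})$ for some $c>0$, the constants
depending only on $m$. It remains so after multiplying by
$\exp(\lambda^{O(1)})$.

We cut $(N_0,\infty)$ into intervals whose endpoints have ratio
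$1+\lambda^{-2}$. A {\em cell} is the set of primes
$p \equiv 1 \pmod 4$ in one of these intervals. It is {\em low} if the
interval lies below $\exp(e^{\lambda/4})$, and {\em high} if it lies
above $\exp(e^{3\lambda/4})$. A {\em box} is a subset of
$\DD \cap [1,N]$ of the form
\[ X = \{ D_0 \, p_1 \cdots p_r : p_i \in X_i \}, \]
where $D_0$ has at most $\sqrt{\lambda}$ prime factors, all at most
$N_0$, and $X_1, \ldots, X_r$ are distinct cells in increasing order.
We also require that $r \le \lambda$, that at least $\lambda/10$ of the
cells are low, and that at least $\lambda/10$ are high. We call an
index $i$ low or high if $X_i$ is. Distinct boxes are disjoint.

\begin{Lemma}
\label{lem:boxes}
The boxes cover a proportion $1-o(1)$ of $\DD \cap [1,N]$.
\end{Lemma}
\begin{Proof}
Let $Q$ be a set of primes $p \equiv 1 \pmod 4$ below $N$, with sum of
reciprocals $\kappa$. Let $\omega_Q(D)$ count those dividing $D$. By
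\cite[Theorem 01]{HT} the average of $t^{\omega_Q(D)}$ is
$O(e^{(t-1)\kappa})$ for $1/2 \le t \le 2$. So if $\kappa \to \infty$
then $\omega_Q(D) \sim \kappa$ for almost all $D$. This gives the four
conditions on the numbers of prime factors, where $\kappa$ is
asymptotic to $\sqrt{\lambda}/2$, $\lambda/2$, $\lambda/8$ and
$\lambda/8$.

The sum of $1/(pp')$ over pairs of primes greater than $t$, lying in a
common cell, is $O(1/\log t)$. The proportion of $D$ divisible by $pp'$
is $O(1/(pp'))$ if $pp' \le \sqrt{N}$, and $O(\sqrt{\log N}/(pp'))$ in
any case. So almost no $D$ has two prime factors in one cell. Finally,
if the product set containing $D$ is not inside $[1,N]$ then
$D > N(1+\lambda^{-2})^{-\lambda}$, and this holds for almost no $D$.
\end{Proof}

We now fix a box $X$, and choose $D \in X$ uniformly at random. All
estimates are uniform in $X$. A {\em pattern} is a linear form
$\varphi$ on $V$ with $\varphi(-1) = 0$ and $\varphi(D)=1$. The pattern
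of an index $i$ is the valuation at $p_i$, which we write
$\xi \mapsto \xi_i$. We say that $D$ is {\em generic} if
\begin{itemize}
\item each pattern occurs for at least $\sqrt{\lambda}$ low indices and
at least $\sqrt{\lambda}$ high indices, and
\item for each $i$ there are at least $\sqrt{\lambda}$ indices $l$ with
$(p_l/p_i) = -1$.
\end{itemize}
This depends only on the history of $D$. Apart from the condition mod
$16$, the distribution of $k(D)$ in the next lemma is that found in
\cite{FK}.

\begin{Lemma}
\label{lem:first}
With probability $1-o(1)$ the integer $D$ is generic. For each
$k \ge 0$ the probability that $k(D)=k$, given $D$ mod $16$, is
$\alpha/\prod_{j=1}^k (2^j-1) + o(1)$.
\end{Lemma}
\begin{Proof}
Let $u$ record the $p_i$ mod $16$, and the symbols $(q/p_i)$ for
$q \mid D_0$. Let $a_{il} \in \F_2$ be the symbol $(p_l/p_i)$. Jutila's
estimate \cite[Lemma 3]{J} states that
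\[ \sum_{p \le P, \, q \le Q} \alpha_p \beta_q \left(\frac{p}{q}\right)
 \ll PQ (\log PQ)^3 (P^{-1/4} + Q^{-1/4}) \]
whenever $|\alpha_p|, |\beta_q| \le 1$. So the average of a non-trivial
character of $(a_{il})_{i<l}$, times the indicator function of a value
of $u$, is negligible. Up to a negligible error we may therefore treat
the $a_{il}$ for $i<l$ as uniform, independent, and independent of $u$.

Let $\xi_0 \ne \pm 1$ be a square-free divisor of $2D_0$. By the prime
number theorem for Dirichlet characters, $\xi_0$ is a square modulo at
most three quarters of the primes in a high cell. (An exceptional zero
can only lower this proportion.) There are $2^{O(\sqrt{\lambda})}$
choices for $\xi_0$. So we may suppose $u$ is such that no $\xi_0$ is a
square modulo every $p_i$. Then the only $\xi \in V$ with
$\xi_1 = \ldots = \xi_r$ are $\pm 1$ and $\pm D$.

Deleting the row and column of $p_r$ from the R\'edei matrix gives a
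symmetric form of corank $k(D)$ on a space $H_0 \oplus H_1$, where
$H_0$ is spanned by the primes dividing $D_0$. Given $u$, the block on
$H_1$ is a uniformly random symmetric matrix, and the other blocks are
fixed. Since $H_0$ meets the radical trivially, the radical is
isomorphic to that of the induced form on
$H_0^\perp/(H_0 \cap H_0^\perp)$. This space embeds in $H_1$, so the
induced form is uniformly random. Its dimension tends to infinity. The
limiting distribution of the corank of a random symmetric matrix is the
one stated; see \cite{Ste}. In particular $|\Vbar| \le \lambda^{1/10}$
with probability $1-o(1)$.

Now fix an exponent vector $\xi$ with $\xi_1, \ldots, \xi_r$ not all
equal. Given $u$, the condition $\xi \in V$ prescribes the $r$ sums
$\sum_{l \ne i} (\xi_i + \xi_l) a_{il}$. The only linear relation
between these is that they add to zero. So $\xi \in V$ with probability
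at most $2^{1-r}$. By Hoeffding's inequality, the number of $\xi$ for
which the average of $(-1)^{\xi_i}$ over the low indices exceeds
$\lambda^{-1/5}$ in absolute value is at most
$2^{r + O(\sqrt{\lambda})} \exp(-\lambda^{3/5}/20)$. So with
probability $1-o(1)$ the only such $\xi$ in $V$ are $\pm 1$ and
$\pm D$. By Fourier inversion on $\Vbar$, each pattern then occurs for
a proportion at least $\lambda^{-1/10} - \lambda^{-1/5}$ of the low
indices. The same applies to the high indices. The second condition for
$D$ to be generic also follows from Hoeffding's inequality.
\end{Proof}

\section{The Cassels-Tate pairing}
\label{sec:ctp}

Let $\PP$ be the set of primes $p \equiv 1 \pmod 4$ up to $N$. Let $G$
be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified
outside $\PP \cup \{2,\infty\}$, and $G_v$ that of the maximal pro-$2$
extension of $\Q_v$. For each $p \in \PP$ we choose a place above $p$.
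This gives a generator $\tau_p \in G$ of inertia, and a Frobenius
element $\sigma_p \in G$. Let $\tau_{-1}$ be complex conjugation, and
let $\tau_2$ be an element of inertia at $2$ that fixes $i$ and moves
$\sqrt{2}$. The $\tau_q$ are dual to the basis $\{-1,2\} \cup \PP$ of
$H^1(G,\F_2) \subset \Q^\times/(\Q^\times)^2$. Thus $\xi(\tau_q)$ is
the exponent $\xi_q$ of $q$ in $\xi$.

Let $F$ be the free pro-$2$ group on the $\tau_q$. It surjects onto
$G$, and every homomorphism $F \to \F_2$ factors via $G$. We choose
lifts $s_p \in F$ of the $\sigma_p$. The choices of places and lifts
will be specified in Section~\ref{sec:cheb}. The following is a case of
Koch's presentation \cite{Ko}.

\begin{Lemma}
\label{lem:koch}
A homomorphism $f$ from $F$ to a finite $2$-group $\Gamma$ factors via
$G$ if it kills $\tau_{-1}^2$, and kills
$s_p \tau_p s_p^{-1} \tau_p^{-p}$ for all $p \in \PP$.
\end{Lemma}
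\begin{Proof}
Let $Z \subset \Gamma$ be central of order $2$. By induction $f$ mod
$Z$ factors via $G$. The obstruction to lifting it to a homomorphism
$\Gal(\overline{\Q}/\Q) \to \Gamma$ lies in $\Br(\Q)[2]$. It vanishes
at every place other than $2$, and so is zero. After twisting by a
quadratic character, the lift factors via $G$. It then differs from $f$
by a homomorphism $F \to Z$.
\end{Proof}

We apply this to cocycles, by viewing them as homomorphisms to a
semidirect product. The {\em local elements} of $F$ are $\tau_{-1}$ at
$\infty$, lifts of three generators of $G_2$ at $2$, and $s_p,\tau_p$
at $p \in \PP$. In each case they correspond to a minimal set of
generators for $G_v$.

Let $T$ be the $2$-adic Tate module of $y^2 = x^3 - x$, with Galois
action $\rho_1$. It is free of rank one over $\Z_2[i]$, where
$\zeta \in \mu_4$ acts by $(x,y) \mapsto (\zeta^2 x,\zeta^3 y)$. The
Tate module of $E'$ is $T$ with the action
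\[ \rho_D(g) = \chi_D(g) \rho_1(g), \qquad
   \chi_D(g) = g(\sqrt[4]{D})/\sqrt[4]{D} = \prod_{q \mid D} \chi_q(g). \]
Let $\pi = 1+i$. The lattices $\pi^n T$ are alternately the Tate
modules of $E'$ and $E$, the inclusions being induced by $\phi$ and
$\phihat$. So $\Sel(n) \subset H^1(G,T/\pi^nT)$. Each $g-1$ maps
$\pi^n T$ into $\pi^{n+1}T$. If $p \mid D$ is odd then $\tau_p$ acts as
$\pm i$, and so $\tau_p-1$ maps $\pi^nT$ onto $\pi^{n+1}T$.

A cocycle $G_v \to T$ is {\em Kummer} if its class comes from
$E'(\Q_v)$. For $v \mid 2D\infty$ let $Y_v$ be the group of $T$-valued
functions on the local elements at $v$, modulo those given by Kummer
cocycles. Let $Y_v^n$ be the image of the functions with values in
$\pi^nT$. We put $Y = \prod Y_v$ and $Y^n = \prod Y_v^n$.

The {\em letters} of $D$ are $-1$, $2$ and the odd primes dividing $D$.
A vector $z = (z_q)$ of elements of $T$, indexed by the letters,
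defines a cocycle $z : F \to T$ with $z(\tau_q) = z_q$, vanishing on
the other generators. Evaluating on the local elements gives
$Mz = (M_vz) \in Y$.

If $p \mid D$ is odd then every class in $H^1(\Q_p,T)$ is Kummer, and
is torsion. So the Kummer cocycles are $g \mapsto (g-1)t$ for
$t \in \pi^{-1}T$. We may therefore identify $Y_p^n = \pi^nT$, with
\begin{equation}
\label{eq:Mp}
 M_p z = z(s_p) - (\sigma_p - 1)(\tau_p-1)^{-1} z_p.
\end{equation}

A Kummer cocycle with values in $\pi^nT$ is Kummer for the curve with
Tate module $\pi^nT$. Hence $Y_v^n/Y_v^{n+1}$ is the quotient of
$\Q_v^\times/(\Q_v^\times)^2$ by $\LL_v$ if $n$ is even, and by
$\LL'_v$ if $n$ is odd. Let $S^* = S'_1$ or $S_1$ accordingly. For
$y \in Y^n$ and $\eta \in S^*$ we put
$[y,\eta] = \sum_v (y_v,\eta)_v$. The term at an odd prime $p$ is
$\eta_p$ times the class of $y_p$ in $\pi^nT/\pi^{n+1}T = \F_2$.

\begin{Lemma}
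\label{lem:M}
Let $n \ge 1$.
\begin{enumerate}
\item If $y \in Y^n$ and $[y,\eta] = 0$ for all $\eta \in S^*$, then
$y \equiv Mb \pmod{Y^{n+1}}$ for some vector $b$ with entries in
$\pi^nT$.
\item We have $\xi \in S_n$ if and only if there is a vector $z$ with
$z_q \equiv \xi_q \pmod{\pi T}$ for all $q$, and $Mz \in Y^n$.
\item Such a $z$ defines an element of $\Sel(n)$, whose Cassels-Tate
pairing with $\eta \in S^*$ is $[Mz,\eta]$.
\end{enumerate}
\end{Lemma}
\begin{Proof}
On graded pieces $M$ is the localisation map on the subgroup of
$\Q^\times/(\Q^\times)^2$ generated by the letters. The image of this
subgroup in $\prod_{v \mid 2D\infty} \Q_v^\times/(\Q_v^\times)^2$ is
its own annihilator. This gives (i).

An element of $\Sel(n)$ is unramified outside $2D\infty$, and is
locally the reduction of a Kummer cocycle. So it gives a vector $z$ as
in (ii). Conversely suppose that $Mz \in Y^n$. Then, modulo
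$\pi^{n+1}T$, the values of $z$ on the local elements at $v$ are those
of a Kummer cocycle plus a character
$\delta_v : G_v \to \pi^nT/\pi^{n+1}T$. By Lemma~\ref{lem:koch}, $z$ is
a cocycle $G \to T/\pi^{n+1}T$. Its reduction mod $\pi^nT$ lies in
$\Sel(n)$. By the definition of the Cassels-Tate pairing in terms of
the Weil pairing \cite[\S 12.2]{PS}, the pairing with $\eta$ is
$\sum_v (\delta_v,\eta)_v = [Mz,\eta]$.
\end{Proof}

The Magnus expansion $\tau_q \mapsto 1+x_q$ sends $s \in F$ to a power
series $\sum_w \eps(w;s) x_w$ over $\Z_2$ in non-commuting variables.
The cocycle relation gives
\begin{equation}
\label{eq:magnus}
 z(s) = \sum \eps(q_1 \cdots q_n; s) \,
   (\tau_{q_1}-1) \cdots (\tau_{q_{n-1}}-1) z_{q_n},
\end{equation}
the sum being over non-empty words in the letters of $D$. A word of
length $n$ contributes an element of $\pi^{n-1}T$, and of $\pi^nT$ if
$z_{q_n} \in \pi T$. For a set of primes $P$ we put
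\[ \mu(s;P;q) = \sum_w \eps(wq;s) \bmod 2, \]
where $w$ runs over the orderings of $P$.

The {\em items} of $D \in X$ are the following quantities. Here $s$
runs over $\tau_2$ and the local elements at the places
$v \mid 2D\infty$.
\begin{itemize}
\item The coefficients $\eps(w;s)$ mod $2^{m+1}$, for $s$ not one of
the generators $\tau_q$, and $w$ a word of length at most $m+1$ in the
letters of $D$.
\item The values $\rho_1(s)$ mod $2^{m+2}$, and $\chi_q(s)$ for
$q \mid D$.
\end{itemize}
We label items using the indices $i$ in place of the primes $p_i$. Each
is then a function on $X$ that depends only on the $p_i$ occurring in
it. There are $\lambda^{O(1)}$ items, each taking $O(1)$ values. They
determine $D$ mod $16$, the Kronecker symbols and the filtered group
$Y$. By~(\ref{eq:Mp}) and~(\ref{eq:magnus}) they also determine $M$
modulo $Y^{m+1}$. Given a set of indices $U$, an item is {\em full} if
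$p_i$ occurs in it for every $i \in U$.

Everything in this section holds, with the same items, after exchanging
$E$ and $E'$. We use this without comment when dealing with $S'_n$ and
$\Theta'_n$.

\section{A reciprocity law}
\label{sec:rec}

Let $I$ be a set of $m$ low indices, $j$ a high index, and
$U = I \cup \{j\}$. We fix $p_i$ for $i \notin U$, and write
$P = \{p_a : a \in I\}$. The {\em Frobenius type} of $D$ consists of
the $\eps(w;s_{p_j})$ mod $2$, for $w$ an ordering of $P$, and the
$\chi_p(s_{p_j})$ for $p \in P$. The {\em type} of $D$ consists of its
Frobenius type, and all items that are not full.

By quadratic reciprocity (needed when $m=1$) the type determines the
first history. We only consider types for which $D$ is generic, and all
$a \in I$ have the same pattern $\varphi$. Let $V_0 = \ker \varphi$.
Every element of $W_l$ or $W'_l$ has a unique representative in $V_0$.
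If $\eta \in V_0$ then $[y,\eta]$ does not involve the components of
$y$ at the primes in $P$.

\begin{Lemma}
\label{lem:type}
The type of $D$ determines its $m$th history.
\end{Lemma}
\begin{Proof}
Let $m \ge 2$. A word in a full item has length at least $m$. So the
type determines $M$ modulo $Y^{m-1}$. For $v \notin P$ it also
determines $M_v$ modulo $Y_v^m$, since the only full items of length
$m$ at such a place are those in the Frobenius type. By
Lemma~\ref{lem:M} it determines the pairings of level less than $m$.
\end{Proof}

For the rest of this section we also fix $p_j$. For each $a \in I$ let
$\ell_a^0, \ell_a^1 \in X_a$ be distinct. For $\omega \in \{0,1\}^I$
let $D^\omega$ be the integer with $p_a = \ell_a^{\omega_a}$, and write
$P^\omega$, $M^\omega$, $\Theta_m^\omega$ for the corresponding
objects. We suppose that the $D^\omega$ all have the same type. The
elements of $V_0$ are then the same rational numbers for all $\omega$.

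\begin{Proposition}
\label{prop:rec}
There is a bilinear form $B$ on $V_0$ with the following properties.
\begin{enumerate}
\item $B(-1,\eta) = \eta_j \sum_\omega \mu(s_{p_j};P^\omega;-1)$.
\item $\sum_\omega \Theta_m^\omega(\xi,\eta) = B(\xi,\eta)$ for all
$\xi,\eta \in V_0$ for which the left side is defined, and likewise for
$\Theta'_m$.
\item $B$ is alternating on the span of $-1$, $S_m \cap V_0$ and
$S'_m \cap V_0$.
\end{enumerate}
\end{Proposition}

Let $d_a = \ell_a^0 \ell_a^1$ and $L = \Q(\sqrt{d_a} : a \in I)$. Let
$\Sigma$ consist of $2$, $\infty$ and the primes dividing every
$D^\omega$. The group $\Gamma = \Gal(L/\Q)$ has basis $g_a$, where
$g_a$ is the image of both $\tau_{\ell_a^0}$ and $\tau_{\ell_a^1}$. The
other generators of $F$ have trivial image. Since the types agree, the
places in $\Sigma$ split completely in $L$, and $\ell_a^0$ and
$\ell_a^1$ have decomposition group $\langle g_a \rangle$. In
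$R = \F_2[\Gamma]$ we put $t_a = g_a - 1$ and
$t_J = \prod_{a \in J} t_a$. Then $t_a^2=0$, and $t_I$ is the sum of
all the elements of $\Gamma$.

By Shapiro's lemma a cocycle $Z : G \to R$ corresponds to a class in
$L^\times/(L^\times)^2$. If $v$ splits completely then the
localisations of this class above $v$ are the co-ordinates of
$Z|_{G_v}$ with respect to the basis $\Gamma$. If $Z(\tau_p)=0$ then
the class is unramified above $p$.

For $\xi \in H^1(G,\F_2)$ let $Z^\xi : F \to R$ be the cocycle with
$Z^\xi(\tau_q) = \xi_q$. As in~(\ref{eq:magnus}), the coefficient of
$t_J$ in $Z^\xi(s)$ is
\begin{equation}
\label{eq:coeff}
 \sum_{\omega \in \{0,1\}^J} \sum_q \xi_q \,
   \mu(s;\{\ell_a^{\omega_a} : a \in J\};q).
\end{equation}
We repeatedly use that an item belonging to the type contributes
nothing to a sum over $\omega_a$, since it takes the same value twice.

Let $\xi \in V_0$. If $s$ is a local element at $v \in \Sigma$ then
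(\ref{eq:coeff}) vanishes for $J \ne \emptyset, I$. So
\begin{equation}
\label{eq:psi}
 Z^\xi(s) = \xi(s) + \psi^\xi_v(s) \, t_I
\end{equation}
for a unique quadratic character $\psi_v^\xi$ of $G_v$, which is
unramified if $v$ is odd. We define
\[ B(\xi,\eta) = \sum_{v \in \Sigma} (\psi_v^\xi,\eta)_v. \]
Now let $\ell = \ell_a^\nu$. Since $\xi$ is a square in $\Q_\ell$, we
see in the same way that
\begin{equation}
\label{eq:e}
 Z^\xi(s_\ell) \equiv e_a^\nu \, t_{I \setminus a} \pmod{t_a},
\end{equation}
where, writing $p_a = \ell_a^{\omega_a}$,
\[ e_a^\nu = \sum_{\omega \, : \, \omega_a = \nu} c_a^\omega
 \qquad \text{ and } \qquad
 c_a^\omega = \sum_q \xi_q \, \mu(s_{p_a}; P^\omega \setminus p_a ; q). \]
If $m=1$ then $c_a^\omega = \xi(\sigma_{p_a}) = 0$.

The cocycle $Z^\xi$ satisfies the relations in Lemma~\ref{lem:koch} at
all places other than the $\ell_a^\nu$. Indeed either $\tau_p$ has
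trivial image in $R \rtimes \Gamma$, or the local elements map into
$R$. At $\ell = \ell_a^\nu$ the relation for a cocycle $Z$ with
$Z(\tau_\ell)=0$ reads $t_a Z(s_\ell) = 0$.

\begin{Lemma}
\label{lem:e}
For $\xi \in V_0$ and $a \in I$ we have $e_a^0 = e_a^1$.
\end{Lemma}
\begin{Proof}
We work modulo $t_a$, that is, over the fixed field $L_a$ of $g_a$.
By~(\ref{eq:e}), $Z^\xi$ mod $t_a$ is a cocycle on $G$.

We next consider $Z^{d_a}$. The sum over $q$ in~(\ref{eq:coeff}) is now
a sum over $\omega_a$. So $Z^{d_a}$ mod $t_a$ vanishes on the local
elements at every $v \in \Sigma$. (At $p_j$ this uses the Frobenius
type.) For $b \ne a$ it likewise vanishes mod $(t_a,t_b)$ on
$s_{\ell_b^\nu}$. The primes $\ell_a^\nu$ split completely in $L_a$. By
Lemma~\ref{lem:koch}, $Z^{d_a}$ mod $t_a$ is also a cocycle on $G$.

We apply Hilbert reciprocity in $L_a$ to these two classes. The second
is trivial above $\Sigma$, and both are unramified outside $\Sigma$ and
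the primes $\ell_a^\nu$. Above $\ell_a^\nu$ the second class is
ramified at exactly one prime. The first is unramified there, and
by~(\ref{eq:e}) takes the value $e_a^\nu$ on Frobenius. Therefore
$e_a^0 + e_a^1 = 0$.
\end{Proof}

\begin{ProofOf}{Proposition~\ref{prop:rec}}
(i) The items making up $\mu(s;P;-1)$ are full only when $s = s_{p_j}$.
So $\psi_v^{-1} = 0$ for $v \ne p_j$, and the term at $p_j$ is as
stated.

(ii) Let $z$ be a lift of $\xi$ with $M^0 z \in Y^m$. Its entries
indexed by $I$ lie in $\pi T$. We compare $M^\omega z$ with $M^0 z$
using~(\ref{eq:magnus}). Only full items can differ.

First let $v \in \Sigma$, and work modulo $Y_v^{m+1}$. The full items
of length $m$ only matter mod $2$, and so are given by the Frobenius
type. A full item of length $m+1$ only matters if its word is an
ordering of $P$ followed by a letter $q$ with $\xi_q = 1$. So
$M_v^\omega z - M_v^0 z$ lies in $Y_v^m$, and is represented by the
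function
\begin{equation}
\label{eq:diff}
 s \mapsto \sum_q \xi_q \big( \mu(s;P^\omega;q) + \mu(s;P^0;q) \big).
\end{equation}
Next, the component of $M^\omega z$ indexed by $a \in I$ lies in
$\pi^{m-1}T$, and its class modulo $\pi^mT$ is $c_a^\omega + c_a^0$.

If $m=1$ then $M^\omega z \in Y^m$, and we put $z^\omega = z$. If
$m \ge 2$ we must correct $z$. Applying Lemma~\ref{lem:M}(iii) with
$n=m-1$, and with $\eta$ the class of the $2$-torsion point, shows that
$\sum_a (c_a^\omega + c_a^0) = 0$. Fix $a_0 \in I$. Since the indices
in $I$ have the same pattern, Lemma~\ref{lem:M}(i) gives, for each
$a \in I \setminus a_0$, a vector $b_a$ with entries in $\pi^{m-1}T$,
such that $M^0b_a$ is non-zero modulo $Y^m$ exactly at $a$ and $a_0$.
The same is then true of $M^\omega b_a$. So
\[ z^\omega = z + \sum_{a \ne a_0} (c_a^\omega + c_a^0) b_a, \]
with the co-efficients taken in $\{0,1\}$, satisfies
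$M^\omega z^\omega \in Y^m$. For $v \in \Sigma$ the class of
$M_v^\omega b_a$ modulo $Y_v^{m+1}$ only involves words of length at
most $2$, with co-efficients taken mod $2$. It is therefore determined
by the type.

It follows that
$\Theta_m^\omega(\xi,\eta) = [M^\omega z^\omega,\eta]$ is the sum of
three terms: a constant, the pairing of~(\ref{eq:diff}) with $\eta$,
and a linear form in the $c_a^\omega$ with co-efficients independent of
$\omega$. On summing over $\omega$ the first term gives $0$, the second
gives $B(\xi,\eta)$, and the third gives $0$ by Lemma~\ref{lem:e}.

(iii) Since $D$ is generic, for each $a \in I$ there is a prime
$q_a \in \Sigma$ that is not a square modulo $\ell_a^0$, and hence not
modulo $\ell_a^1$. For $\xi \in V_0$ we put
\[ Z = Z^\xi + \sum_{a \in I} e_a^0 \, t_{I \setminus a} \, Z^{q_a}. \]
By~(\ref{eq:e}) and Lemma~\ref{lem:e} we have $t_a Z(s_\ell) = 0$ for
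$\ell = \ell_a^0, \ell_a^1$. So $Z$ is a cocycle on $G$. The
corresponding class $\beta \in L^\times/(L^\times)^2$ is unramified
outside $\Sigma$. Let $\theta_g \in \Q^\times/(\Q^\times)^2$, for
$g \in \Gamma$, be the co-ordinates of
$\xi \otimes 1 + \sum_a e_a^0 \, q_a \otimes t_{I \setminus a}$. They
are supported on $\Sigma$. In additive notation we have
$\sum_g \theta_g = \xi$, since $e_a^0=0$ if $m=1$.
Equation~(\ref{eq:psi}) also holds for $Z^{q_a}$, so the localisations
of $\beta$ above $v \in \Sigma$ are the $\theta_g + \psi^\xi_v$.

Let $\eta \in V_0$ give $\beta'$ and $\theta'_g$ in the same way. By
Hilbert reciprocity, first in $L$ and then in $\Q$, we have
\[ 0 = \sum_{v \in \Sigma} \sum_{g \in \Gamma}
 (\theta_g + \psi_v^\xi, \theta'_g + \psi_v^\eta)_v
 = B(\xi,\eta) + B(\eta,\xi). \]
So $\xi \mapsto B(\xi,\xi)$ is additive. If $m=1$ the result now
follows from (i) and (ii), since $\Theta_1$ and $\Theta'_1$ are
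alternating.

Suppose $m \ge 2$. Let $h = g_a g_b$ for some $a \ne b$, and let $L_0$
be its fixed field. The extension $L/L_0$ is unramified, and is split
above $\Sigma$. Inducing the quadratic character $\beta$ from $L$ to
$L_0$ gives a real representation of dimension $2$. Its second
Stiefel-Whitney class belongs to $\Br(L_0)[2]$. The representation is
unramified outside $\Sigma$, so the local invariants there are zero. At
a place above $\Sigma$ it is the sum of two quadratic characters, and
the local invariant is their Hilbert symbol. Since the invariants sum
to zero,
\[ 0 = \sum_{v \in \Sigma} \, \sum_{g \in \Gamma/\langle h \rangle}
 (\theta_g + \psi_v^\xi, \theta_{gh} + \psi_v^\xi)_v
 = B(\xi,\xi) + 2^{m-1} \sum_{v \in \Sigma} (\psi_v^\xi,\psi_v^\xi)_v. \]
Therefore $B(\xi,\xi)=0$.
\end{ProofOf}

\section{An estimate for Frobenius elements}
\label{sec:cheb}

Let $U$ be a set of $n \ge 2$ indices. The box norm of a function
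$f : \prod_{i \in U} X_i \to [-1,1]$ is defined by
\[ \|f\|^{2^n} = \EE \prod_{\omega \in \{0,1\}^U}
   f\big((p_i^{\omega_i})_{i \in U}\big), \]
where $\EE$ denotes the average over all $p_i^0, p_i^1 \in X_i$. A {\em
cylinder function} is a product of functions with values in $[-1,1]$,
each of which is independent of at least one variable. Applying the
Cauchy-Schwarz inequality once in each variable (see \cite{G}) shows
that
\begin{equation}
\label{eq:cs}
 |\EE(fg)| \le \|f\| \qquad \text{ and } \qquad \|fg\|^{2^n} \le \|f\|
\end{equation}
for every cylinder function $g$. The second inequality follows from the
first on fixing the $p_i^1$.

\begin{Proposition}
\label{prop:cheb}
The places above the primes $p \in \PP$, and the lifts $s_p$, may be
chosen so that the following functions all have negligible box norm.
Here $I$ is any set of $m$ low indices, $P = \{p_a : a \in I\}$, and
$j$ is any high index.
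\begin{enumerate}
\item The function $(-1)^{\mu(s_{p_j};P;p_k)}$, where $k \notin I$ is
low and $U = I \cup \{k,j\}$.
\item The function $(-1)^{\mu(s_{p_j};P;-1)}$ times the indicator
function of any Frobenius type, where $U = I \cup \{j\}$.
\end{enumerate}
\end{Proposition}
\begin{Proof}
We make the choices independently at random, using Haar measure. First
we conjugate each pair $(\tau_p,\sigma_p)$ by a random element of $G$.
Then we choose each $s_p$ in its fibre of $F \to G$. There are
$\lambda^{O(1)}$ functions $f$ to consider. So it suffices to show that
for each of them the expected value of $\|f\|^{2^n}$ is negligible.

Fix $p_i^0, p_i^1$ for $i \in U \setminus j$, and let $Q$ be the set of
these primes. With negligible error we may assume they are distinct.
Their contribution to $\|f\|^{2^n}$ is the square of the average of
$H(s_p)$ over $p \in X_j$. Here $H : F \to \{0,\pm 1\}$ is the product
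over $\omega \in \{0,1\}^{U \setminus j}$ of the expression defining
$f$. We set $H=0$ on elements that move $\sqrt{-1}$. Then $H$ factors
via a quotient $\Delta$ of $F$ of bounded order, in which $\tau_p = 1$
for $p \in \PP \setminus Q$.

Write $P^0 = \{\ell_1,\ldots,\ell_m\}$. Let $q = p_k^0$ in case (i),
and $q=-1$ in case (ii). We put
\[ \zeta = [\tau_{\ell_1},[\tau_{\ell_2},\ldots,
   [\tau_{\ell_m},\tau_q]\ldots]]. \]
The Magnus expansion of $\zeta - 1$ starts in degree $m+1$. Its terms
of that degree are orderings of $P^0 \cup \{q\}$, and exactly one of
them ends in $q$. So multiplication by $\zeta$ changes the value of
$\mu$ for $\omega=0$, and for no other $\omega$. If $m \ge 2$ it
preserves the Frobenius types, since $\Q(i,\sqrt[4]{\ell})$ has Galois
group of class $2$. In case (ii) with $m=1$ we achieve the same by
using $\zeta \tau_{\ell_1}^2$ in place of $\zeta$. Thus
$H(\zeta s) = -H(s)$, where $\zeta$ lies in the Frattini subgroup.
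Hence
\begin{equation}
\label{eq:orth}
 \sum_{s \in \Delta} H(s) \vartheta(s) = 0
 \quad \text{ for every homomorphism } \vartheta : \Delta \to \{\pm 1\}.
\end{equation}

The quotient of $\Delta$ by the image of $\ker(F \to G)$ is the Galois
group of a field $K$ unramified outside $Q \cup \{2,\infty\}$. The
field and this identification depend only on the places chosen above
$Q$. Given these places, the images in $\Delta$ of the $s_p$ for
$p \in X_j$ are independent. Each is uniformly distributed on the
inverse image of the Frobenius class of $p$.

The field $K$ has bounded degree, and its discriminant has logarithm
$O(e^{\lambda/4})$. Let $\log x \ge e^{3\lambda/4}$. By the effective
Chebotarev theorem \cite{LO}, the number of primes up to $x$ with
Frobenius class $C$ is
\[ \frac{|C|}{[K:\Q]} \big( \operatorname{Li}(x)
  - \vartheta(C) \operatorname{Li}(x^{\beta}) \big)
  + O\big(x e^{-c\sqrt{\log x}}\big). \]
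The second term is present only if $\zeta_K$ has an exceptional zero
$\beta$. This zero is simple, and so $\vartheta$ is a quadratic
character \cite[Theorem~3]{Sta}. By~(\ref{eq:orth}) both main terms
cancel. So the average of $H(s_p)$ over $X_j$ has negligible expected
value. Its variance is at most $1/|X_j|$, which is also negligible.
\end{Proof}

\section{Equidistribution of the pairings}
\label{sec:equi}

\begin{ProofOf}{Theorem~\ref{thm:equi}}
By Lemmas~\ref{lem:boxes} and~\ref{lem:first} we may work in a single
box $X$, and consider only generic histories $h$. We make choices as in
Proposition~\ref{prop:cheb}. The dual of ${\mathcal B}_h$ is
$\wedge^2 W_m \oplus \wedge^2 W'_m$ if $m$ is odd, and
$W_m \otimes W'_m$ if $m$ is even. There are $\exp(\lambda^{O(1)})$
pairs $(h,\Lambda)$ with $\Lambda$ in this dual. By Fourier inversion
it suffices to show that
\begin{equation}
\label{eq:goal}
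 \EE \big( 1_h \, (-1)^{\Lambda(\Theta(D))} \big)
\end{equation}
is negligible whenever $\Lambda \ne 0$.

By Lemma~\ref{lem:local} the map $W'_m \to \Vbar$ is injective. The
kernel of $W_m \to \Vbar$ is $\langle -1 \rangle$ if $-1 \in S_m$, and
is trivial otherwise. Let $\overline{\Lambda}$ be the image of
$\Lambda$ in $\wedge^2 \Vbar$, where for $m$ odd we add the images of
the two components. We distinguish two cases.

\medskip

{\em Case $\overline{\Lambda} \ne 0$.} We write $\Lambda(\Theta)$ as a
sum of terms $\Theta_m(\xi,\eta)$ and $\Theta'_m(\xi,\eta)$. Let $A$ be
the sum of the corresponding tensors $\xi \otimes \eta$, viewed as a
bilinear form on the dual of $\Vbar$. It is not symmetric. So there are
linear forms $u,u'$ on $\Vbar$ with $A(u,u')=1$ and $A(u',u)=0$. Let
$\varphi$ be any pattern. We choose a set $I$ of $m$ low indices with
pattern $\varphi$, a low index $k$ with pattern $\varphi+u$, and a high
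index $j$ with pattern $\varphi+u'$. Let $U = I \cup \{k,j\}$, and fix
the primes outside $U$.

The full items are the $\eps(w;s_{p_a})$, where $a \in U$ and $w$ is an
ordering of the other $m+1$ primes indexed by $U$. They do not affect
$M$ modulo $Y^m$. We fix the values of all other items. This determines
the history, and the lifts $z$ in Lemma~\ref{lem:M}. For
$\xi,\eta \in \ker\varphi$, equation~(\ref{eq:magnus}) then gives
\[ \Theta_m(\xi,\eta) = \text{constant}
  + \xi_k \eta_j \, \mu(s_{p_j};P;p_k)
  + \xi_j \eta_k \, \mu(s_{p_k};P;p_j), \]
and the same holds for $\Theta'_m$. By our choice of $u$ and $u'$, it
follows that $\Lambda(\Theta(D))$ is $\mu(s_{p_j};P;p_k)$ plus a
constant. The indicator function of the chosen values is a cylinder
function, and there are $\exp(\lambda^{O(1)})$ choices for these
values. So~(\ref{eq:goal}) is negligible by~(\ref{eq:cs}) and
Proposition~\ref{prop:cheb}(i).

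\medskip

{\em Case $\overline{\Lambda} = 0$.} Let $\varphi$ be a pattern, and
$V_0 = \ker \varphi$. Then $V_0 = \langle -1 \rangle \oplus \Vbar$,
where we identify $\Vbar$ with the positive elements of $V_0$. The
representatives in $V_0$ of the elements of $W'_m$ are positive. The
representative of $\xi \in W_m$ is $\xi(-D)^{\varphi(\xi)}$. We write
$\sgn_\varphi(\xi) \in \F_2$ for its sign. The image of $\Lambda$ in
$\wedge^2 V_0$ is then $(-1) \wedge \eta$, where $\eta$ is the image in
$\Vbar$ of the contraction of $\Lambda$ with $\sgn_\varphi$. For $m$
odd, only the component in $\wedge^2 W_m$ is contracted.

We claim that $\eta \ne 0$ for some $\varphi$. Adding a linear form on
$\Vbar$ to $\varphi$ adds the same form to $\sgn_\varphi$, and
$\sgn_\varphi(-1) = 1$ if $-1 \in S_m$. So the forms $\sgn_\varphi$
span the dual of $W_m$. For $m$ even this proves the claim. For $m$
odd, the component of $\Lambda$ in $\wedge^2 W_m$ is non-zero, since
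$\wedge^2 W'_m$ injects into $\wedge^2 \Vbar$. Its contractions
therefore span a subspace of $W_m$ of dimension at least $2$, and this
has non-zero image in $\Vbar$.

We fix such a $\varphi$. We choose a set $I$ of $m$ low indices with
pattern $\varphi$, and a high index $j$ with $\eta_j=1$. Let
$U = I \cup \{j\}$, and fix the primes outside $U$. By
Lemma~\ref{lem:type}, $1_h$ is a sum of $\exp(\lambda^{O(1)})$
indicator functions $1_t$ of types $t$. Whenever the $D^\omega$ all
have type $t$, Proposition~\ref{prop:rec} gives
\[ \sum_\omega \Lambda(\Theta(D^\omega)) = B(-1,\eta)
  = \sum_\omega \mu(s_{p_j};P^\omega;-1). \]
The outer two sums are also equal when $\ell_a^0 = \ell_a^1$ for some
$a$, since both then vanish. Therefore
\[ \big| \EE \big( 1_t (-1)^{\Lambda(\Theta(D))} \big) \big|
 \le \big\| 1_t (-1)^{\Lambda(\Theta(D))} \big\|
 = \big\| 1_t (-1)^{\mu(s_{p_j};P;-1)} \big\|. \]
Now $1_t$ is a cylinder function times the indicator function of a
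Frobenius type. So the right side is negligible by~(\ref{eq:cs}) and
Proposition~\ref{prop:cheb}(ii).
\end{ProofOf}

\section{Computing the density}
\label{sec:density}

\begin{ProofOf}{Theorem~\ref{thm:main}}
Consider the random process that starts from $W_1$ and $W'_1$, and at
each step chooses the pairings uniformly and passes to their kernels.
By Theorem~\ref{thm:equi} it describes, in the limit $N \to \infty$,
any fixed number of descents. If $\dim W_m + \dim W'_m \ge 2$ then this
sum drops within two steps with probability at least $1/2$. Once the
sum is at most $1$, all later pairings vanish. By
Lemma~\ref{lem:first} the initial dimensions are bounded outside a set
of arbitrarily small density. So the upper density of the $D$ with
$\dim W_m + \dim W'_m \ge 2$ tends to $0$ as $m \to \infty$. This
proves the statement about coranks. It also shows that the density we
want is the probability that $-1$ survives in the random process.

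If $D \equiv 1 \pmod{16}$ then the sum of dimensions is even, by
Lemma~\ref{lem:local}, and so this probability is $0$. If
$D \equiv 13 \pmod{16}$ there is nothing to prove. In the remaining
cases $\dim W_1 = k+1$ and $\dim W'_1 = k$, where $k=k(D)$, and $-1$ is
a non-zero element of $W_1$. It lies in $W_2$ with probability
$2^{-k}$. Given that it does, we have $\dim W_2 = b+1$ with probability
$A(k,b)$.

We take the remaining pairings in groups of three, namely $\Theta'_l$,
$\Theta_{l+1}$, $\Theta_{l+2}$ for $l$ odd. Let $H_l$ be a vector space
with subspace $W'_l$ and quotient $W_{l+1}$. A uniformly random
alternating form on $H_l$ induces in turn
\begin{itemize}
\item an alternating form on $W'_l$, say with kernel $W'_{l+1}$;
\item a pairing on $W_{l+1} \times W'_{l+1}$, say with kernels
$W_{l+2}$ and $W'_{l+2}$;
\item an alternating form on $W_{l+2}$, defined using lifts orthogonal
to $W'_l$, say with kernel $W_{l+3}$.
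\end{itemize}
Each is uniformly distributed given the earlier ones. The radical
$H_{l+2}$ of the form on $H_l$ has subspace $W'_{l+2}$ and quotient
$W_{l+3}$. So the rest of the process amounts to starting from
$H_1 = W_2 \oplus W'_1$, and repeatedly passing to the radical of a
random alternating form.

Since $\dim H_1 = k+b+1$ is odd, this almost surely ends with a line.
By symmetry the line is uniformly distributed. The class $-1$ survives
if and only if the generator of this line is one of the $2^k$ vectors
projecting to $-1 \in W_2$. So given $k$, the probability of survival
is
\[ 2^{-k} \sum_{b=0}^k A(k,b) \, \frac{2^k}{2^{k+b+1}-1}. \]
Averaging over $k$, using Lemma~\ref{lem:first}, gives $\gamma$.
\end{ProofOf}

For $k=0,1,2$ the probabilities of survival are $1$, $1/7$ and
$19/217$. Collecting terms according to the value of $k+b$ gives
\[ \gamma = \alpha \left( 1 + \frac{1}{6} + \frac{151}{22320}
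   + \ldots \right) = 0.419422\ldots \times 1.173493\ldots \]

\begin{ProofOf}{Corollary~\ref{cor:main}}
Apart from $2$, the even elements of $\DD$ are twice the odd ones, and
so they have density $1/3$. The odd elements are equally divided
between the classes $1,5,9,13$ mod $16$, since this is true of the
primes in a high cell. So the classes $2,5,9,10$ have total density
$2/3$, and by Lemma~\ref{lem:local} the everywhere locally soluble
curves have density $5/6$. By Theorem~\ref{thm:main} the curves
surviving every descent have density $2\gamma/3$. This gives the upper
bound. For almost all of these curves the $2^\infty$-Selmer corank is
at most $1$. The $2$-converse theorem then shows that $\Sha(E/\Q)$ is
finite. So the class of $C_D$ is trivial, and $C_D$ has a rational
point.
\end{ProofOf}

\end{document}
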